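\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{neu}{}[section]
\newtheorem{Thm}[neu]{Theorem}
\newtheorem{Prop}[neu]{Proposition}
\newtheorem{Lemma}[neu]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[neu]{Definition}
\newtheorem{Ex}[neu]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\tM}{\widetilde M}
\newcommand{\Symp}{\mathit{Symp}}
\newcommand{\HS}{\mathit{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\fix}{fix}
\numberwithin{equation}{section}

\begin{document}
\title[Kazhdan groups of symplectomorphisms]
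{Kazhdan groups of symplectomorphisms\\
on symplectically aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study symplectic actions of groups with Kazhdan's property (T).
On a class of symplectically aspherical manifolds which includes tori,
products of surfaces of positive genus and compact ball quotients,
we show that every such action which is trivial on the fundamental group
has finite image. This applies to uniform lattices of higher rank,
with no restriction on the dimension of the manifold.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M,\om)$ be a closed connected symplectic manifold of dimension $2n$.
It is called {\em symplectically aspherical} if $\om$ and $c_1(M)$ vanish on $\pi_2(M)$.
A discrete group is a {\em Kazhdan group} if each of its unitary representations
with almost invariant vectors has a non-zero invariant vector.
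The basic examples are the {\em higher rank lattices}, by which we mean lattices in
connected simple Lie groups with finite center and real rank at least two.
Such groups do act by symplectomorphisms, as $Sp(2n,\Z)$ does on $\T^{2n}$,
but this action is visible on the fundamental group.
We ask whether there are infinite actions which are not,
for instance actions through the identity component $\Symp_0(M,\om)$
of the group $\Symp(M,\om)$ of smooth symplectomorphisms.

Polterovich \cite{Pol} obtained obstructions for {\em non-uniform} lattices
from the growth of the differential under iteration.
Recall that $(M,\om)$ with $\pi_2(M)=0$ is {\em symplectically hyperbolic}
if the lift of $\om$ to the universal cover $\tM$ has a bounded primitive.
Extending Polterovich's work, Bae \cite{Bae} proved that on these manifolds the growth is
at least linear for every non-trivial element of $\Symp_0(M,\om)$.
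It follows that this group is torsion free and that non-uniform higher rank lattices
have finite image in it.
The latter conclusion uses distorted elements, and uniform lattices have none.

The general finiteness theorems of the Zimmer program for uniform lattices require
$\dim M$ to be small compared with the Lie group, see \cite{BFH} and the survey \cite{Fi}.
The recent preprint \cite{PT} treats, among other things,
area-preserving actions of Kazhdan groups on surfaces.
In arbitrary dimension, Charles and Polterovich \cite{CP} used quantization to constrain
Hamiltonian actions of groups which cannot be approximated by unitary matrices.
To the best of my knowledge, it has remained open whether a uniform higher rank lattice,
or any infinite Kazhdan group, embeds in $\Symp_0$ of some torus or some ball quotient.
We will prove the following statement. The conditions in (i) are recalled in
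Section~\ref{sec:A}.\\[-2mm]

\noindent{\bf Main Theorem.}
{\it Let $(M,\om)$ be a closed connected symplectically aspherical manifold and let $G$ be a
Kazhdan group. Assume one of the following.
\begin{enumerate}
\item[(i)] $\pi_1(M)$ has property A and is an iterated extension of groups with the
Haagerup property.
\item[(ii)] $\pi_1(M)$ is word hyperbolic and $G$ is a higher rank lattice.
\end{enumerate}
Then a homomorphism $G\to\Symp(M,\om)$ has finite image whenever its image in
$\mathit{Out}(\pi_1(M))$ is finite. In particular, every homomorphism
$G\to\Symp_0(M,\om)$ has finite image.}\\[-2mm]

Case (i) covers every symplectic form on a torus, a solvmanifold, a surface bundle whose base and
fiber are surfaces of positive genus, a compact quotient of a complex ball or a polydisc,
or a product of these.
Case (ii) covers every closed symplectic manifold with a metric of negative curvature.
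For a ball quotient of complex dimension at least two, $\mathit{Out}(\pi_1(M))$ is finite by
Mostow rigidity, so the whole group $\Symp(M,\om)$ has no infinite Kazhdan subgroup.
If the manifold in Main Theorem is symplectically hyperbolic,
then every homomorphism $G\to\Symp_0(M,\om)$ is trivial, by \cite{Bae}.

I do not know how to remove the assumption on $\pi_1(M)$.
It excludes, for example, compact quotients of irreducible Hermitian symmetric spaces of
non-compact type and rank at least two.
For these we only obtain the weaker Theorem~\ref{thm:set}.

One step of our proof is related to the idea of \cite{Bae} that the flux is the area of a torus in the
mapping torus, and that it is the obstruction to a bounded primitive there.
Bae uses this to get growth from a non-zero flux. In our setting,
property (T) forces the flux to vanish, and the resulting bounds show that the action on the
prequantum bundle of $(\tM,k\om)$ varies uniformly continuously with the {\em real} parameter $k$.
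After quantization we get a path of almost representations of $G$ with error $O(1/k)$.
We transport almost invariant operators along this path, from an arbitrarily large level
down to a fixed one.
The main point is that the loss in each step is nearly quadratic in the error,
so that the losses are summable.
At a fixed level everything is locally finite dimensional, and this forces finite orbits.

Several ingredients are borrowed.
Real powers of the prequantum bundle on $\tM$ are Gromov's device \cite{Gro}.
The action cocycle appears in \cite{Pol} and \cite{GK}.
The quantization follows Zelditch \cite{Ze} and Charles \cite{Ch}, and almost representations
with error $O(1/k)$ were constructed for closed manifolds and integer $k$ in \cite{CP}.
We give a direct proof in our non-compact setting.
The last step is modeled on Wassermann's use of property (T) to contradict exactness \cite{Wa}.

\section{Preliminaries}

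Throughout, $(M,\om)$ is symplectically aspherical and $\Lambda=\pi_1(M)$.
We fix a compatible almost complex structure $J$ and use the metric $\om(\cdot,J\cdot)$.
Lifts to $\tM$ are denoted by the same letters.
The ball of radius $R$ about a fixed point of $\tM$ is denoted by $B(R)$.

\subsection{Kazhdan groups}
We refer to \cite{BHV} for the following facts.
A Kazhdan group is finitely generated and has finite abelianization.
Its quotients and its finite index subgroups are Kazhdan,
and its first cohomology with coefficients in any unitary representation vanishes.
By a theorem of Serre, a countable central extension of a Kazhdan group is Kazhdan if its
abelianization is finite.
By a theorem of Shalom \cite{Sha}, every Kazhdan group is a quotient of a finitely presented one.

\begin{Lemma}\label{lem:central}
Let $1\to Z\to\widehat G\to G\to1$ be a central extension of a Kazhdan group $G$.
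Then $\widehat G$ contains a Kazhdan subgroup whose image has finite index in $G$.
\end{Lemma}

\begin{proof}
After lifting generators of $G$ we may assume that $\widehat G$ is finitely generated.
Let $\widehat G\to\Z^b$ be its abelianization modulo torsion.
The image of $Z$ has finite index in $\Z^b$.
Choose $Z_0\subset Z$ which maps isomorphically onto this image.
Then $\widehat G/Z_0$ is Kazhdan by Serre's theorem,
and the kernel of $\widehat G\to\Z^b$ embeds in it with finite index.
\end{proof}

\begin{Thm}[\cite{Th}]\label{thm:thurston}
Let $G$ be a finitely generated group of $C^1$-diffeomorphisms of a connected manifold with
$H^1(G,\R)=0$. If $G$ fixes a point and acts trivially on the tangent space at that point,
then $G$ is trivial.
\end{Thm}

\subsection{Property A and the Haagerup property}\label{sec:A}
We use property A in its formulation by partitions of unity, transferred from $\Lambda$ to $\tM$.

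\begin{Def}\label{def:A}
The group $\Lambda$ has {\em property A} if for all $\ell,\eta>0$ there are $R>0$ and Borel
functions $\chi_\gamma\geq0$ on $\tM$, $\gamma\in\Lambda$, such that $\chi_\gamma$ vanishes outside
$\gamma^{-1}B(R)$ and
\[
\sum_\gamma\chi_\gamma^2=1,\qquad
\sum_\gamma|\chi_\gamma(x)-\chi_\gamma(y)|^2\leq\eta^2\quad\text{if } d(x,y)\leq\ell .
\]
A countable group has the {\em Haagerup property} if it has a unitary representation with
almost invariant vectors all of whose matrix coefficients vanish at infinity.
We call $\Lambda$ an {\em iterated extension} of such groups if there is a chain
$\Lambda=\Lambda_0\rhd\Lambda_1\rhd\dots\rhd\Lambda_m=1$ in which every
$\Lambda_j/\Lambda_{j+1}$ has the Haagerup property.
\end{Def}

\begin{Ex}
Amenable, linear and word hyperbolic groups have property A, and it is preserved by extensions.
Amenable groups, and discrete subgroups of products of the groups $SO(m,1)$ and $SU(m,1)$,
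have the Haagerup property. See \cite{BO}, \cite{CCJJV}.
\end{Ex}

Let $\cG$ be the group of symplectomorphisms of $\tM$ which commute with $\Lambda$.
It is a central extension, by the center of $\Lambda$, of the kernel of
$\Symp(M,\om)\to\mathit{Out}(\Lambda)$.
Each element of $\cG$ moves points a bounded distance.
The next lemma is a form of a standard fact on cocycles, compare \cite{Jo}.

\begin{Lemma}\label{lem:set}
Let $\Lambda$ be an iterated extension of groups with the Haagerup property.
Then every Kazhdan group $G\subset\cG$ preserves a Borel subset of $\tM$ of finite positive volume.
\end{Lemma}

\begin{proof}
We construct such sets $\Om_j\subset\tM/\Lambda_j$ by induction, starting with $\Om_0=M$.
Let $\Om'$ be the preimage of $\Om_j$ in $\tM/\Lambda_{j+1}$,
and let $\cK$ be a separable representation of $Q=\Lambda_j/\Lambda_{j+1}$ as in
Definition~\ref{def:A}.
The group $G$ acts unitarily on the $Q$-equivariant maps $\Om'\to\cK$ whose norm lies in
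$L^2(\Om_j)$.
The maps which are constant on a Borel fundamental domain, with almost invariant values,
are almost invariant. Hence there is a $G$-invariant map $\psi\neq0$.
Take $v\neq0$ in its essential range and put
$\Om_{j+1}=\{\|\psi-v\|<\|v\|/4\}$.
If $x$ and $qx$ lie in this set, then $\|qv-v\|<\|v\|/2$, which holds for only finitely many
$q\in Q$. So $\Om_{j+1}$ has finite volume.
\end{proof}

\subsection{Flux and the mapping torus}\label{sec:flux}
Fix a primitive $\lambda$ of $\om$ on $\tM$.
Let $\widehat\cG$ be the group of pairs $(\varphi,A)$ with $\varphi\in\cG$ and
$\varphi^*\lambda-\lambda=dA$, with the product
$(\varphi,A)(\varphi',A')=(\varphi\varphi',A\circ\varphi'+A')$.
It is a central extension of $\cG$ by $\R$. We usually write $\varphi$ for the pair.
For $\gamma\in\Lambda$ choose a function $B_\gamma$ with $\gamma^*\lambda-\lambda=dB_\gamma$.

\begin{Prop}\label{prop:flux}
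If $(\varphi,A)$ lies in a Kazhdan subgroup of $\widehat\cG$, then for all $\gamma\in\Lambda$
\begin{equation}\label{eqn:flux}
A+B_\gamma\circ\varphi-B_\gamma=A\circ\gamma .
\end{equation}
\end{Prop}

\begin{proof}
Since $\varphi$ commutes with $\gamma$, both sides have differential
$\varphi^*\gamma^*\lambda-\gamma^*\lambda$. So they differ by a constant.
By the product formula this constant is a homomorphism $\widehat\cG\to\R$,
and therefore it vanishes on Kazhdan subgroups.
\end{proof}

By Stokes' theorem the constant is, up to sign, the area of the torus over $\gamma$ in the mapping
torus of $\varphi$. For a symplectic isotopy it is the flux through $\gamma$, as in
\cite[Proposition 3.3]{Bae}.
We will use (\ref{eqn:flux}) in the following way.
On the ball $\gamma^{-1}B(R)$, both the primitive $\lambda+dB_\gamma$ and the corresponding action
function $A+B_\gamma\circ\varphi-B_\gamma$ are bounded independently of $\gamma$.

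\subsection{Almost representations}\label{sec:almost}
Let $G$ be a Kazhdan group with a finite presentation.
Let $F$ be the free group on the generators, and let $S\subset F$ consist of the generators and
their inverses. Fix a sign $z_r=\pm1$ for each relator $r$.
The constants in this subsection depend only on the presentation.

\begin{Def}
An {\em $\ep$-representation} is a unitary representation $\rho$ of $F$ with
$\|\rho(r)-z_r\|\leq\ep$ for all relators $r$.
Given contractions $\rho(s)$ on $\cK$ and $\rho'(s)$ on $\cK'$, $s\in S$,
an {\em $\eta$-intertwiner} from $\rho$ to $\rho'$ is a contraction $V:\cK\to\cK'$ such that
\[
\|V\psi\|\geq(1-\eta)\|\psi\|,\qquad\|\rho'(s)V-V\rho(s)\|\leq\eta
\qquad\text{for all }\psi\in\cK,\ s\in S.
\]
\end{Def}

Let $\varrho$ and $\rho$ be $\ep$-representations on $\cH$ and $\cK$.
Then $F$ acts unitarily on the space $\HS(\cH,\cK)$ of Hilbert--Schmidt operators by
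$w\cdot\xi=\rho(w)\xi\varrho(w)^{-1}$, and each relator acts within $2\ep$ of the identity.
We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm and $\|\cdot\|_1$ for the trace norm. Put
\[
\mu\xi=\frac12\xi+\frac1{2|S|}\sum_{s\in S}s\cdot\xi .
\]
Thus $\mu^N\xi=\EE[w\cdot\xi]$, where $w$ is the position of the lazy random walk on $F$ after
$N$ steps. We have $0\leq\mu\leq1$ and
$\sum_s\|s\cdot\xi-\xi\|_2^2=4|S|\langle(1-\mu)\xi,\xi\rangle$.
The spectral gap for almost representations is known \cite{MY}.
We need it with a quadratic error, which follows from a rescaling argument in the manner of
\cite{Sha}.

\begin{Lemma}\label{lem:gap}
There are $\kappa\in(0,\frac12)$ and $C>0$ such that the spectrum of $\mu$ is always contained in
$[0,1-\kappa]\cup[1-C\ep^2,1]$.
\end{Lemma}

\begin{proof}
Otherwise there is a sequence of examples with spectral values $t_j$ of $1-\mu$ such that
$j\ep_j^2<t_j<1/j$. Choose unit vectors with $\|(1-\mu-t_j)\xi_j\|_2\leq t_j/j$ and put
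$b_j(w)=t_j^{-1/2}(w\cdot\xi_j-\xi_j)$. Then
\[
\sum_s\|b_j(s)\|_2^2\to4|S|,\qquad\Big\|\sum_sb_j(s)\Big\|_2\to0,\qquad\|b_j(r)\|_2\to0
\]
for every relator $r$.
In an ultraproduct we obtain a unitary representation of $G$ and a cocycle $b\neq0$ with
$\sum_sb(s)=0$. It is a coboundary, say $b(s)=s\zeta-\zeta$. But then
$\sum_s\|b(s)\|^2=-2\,\mathrm{Re}\langle\sum_sb(s),\zeta\rangle=0$, a contradiction.
\end{proof}

We denote by $E$ the spectral projection of $\mu$ for $(1-\kappa,1]$. For $s\in S$ we get
\begin{equation}\label{eqn:E}
\|s\cdot E\xi-E\xi\|_2\leq C\ep\|\xi\|_2,\qquad
\|\xi-E\xi\|_2\leq C\max_{s\in S}\|s\cdot\xi-\xi\|_2 .
\end{equation}
The next proposition is the step which we will iterate. The loss in it does not involve $\eta_0$.

\begin{Prop}\label{prop:step}
There are $\eta_0,\ep_0>0$ with the following property.
Let $\varrho,\rho,\rho'$ be $\ep$-representations on $\cH,\cK,\cK'$ with $0<\ep\leq\ep_0$,
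and let $E,E'$ be the above projections on $\HS(\cH,\cK)$ and $\HS(\cH,\cK')$.
If there is an $\eta_0$-intertwiner $V$ from $\rho$ to $\rho'$,
then there is a contraction $Y:\cK\to\cK'$ such that
\[
\|E'(Y\xi)\|_2\geq(1-\ep^{3/2})\|\xi\|_2\qquad\text{whenever }\xi=E\xi .
\]
\end{Prop}

\begin{proof}
Operators between $\cK$ and $\cK'$ act on the Hilbert--Schmidt spaces by left multiplication.
Put $N=\lceil\ep^{-1/20}\rceil$ and $W=\EE[\rho'(w)V\rho(w)^{-1}]$,
where $w$ is the position of the walk after $N$ steps.
Then $\mu^N=E+O(N\ep^2)$, and likewise for $E'$. For $\xi=E\xi$, (\ref{eqn:E}) gives
\[
\mu^N(V\xi)=\EE\big[\rho'(w)V\rho(w)^{-1}(w\cdot\xi)\big]=W\xi+O(N\ep\|\xi\|_2).
\]
Hence $WE=E'VE+O(N\ep)$.
The same argument for $V^*$ gives, after taking adjoints, $E'W=E'VE+O(N\ep)$.
With $D=1-W^*W$ we therefore have $0\leq D\leq1$ and
\begin{equation}\label{eqn:comm}
E'W-WE=O(N\ep),\qquad ED-DE=O(N\ep).
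\end{equation}
By (\ref{eqn:E}), $\|(1-E')VE\|=O(\eta_0+\ep)$.
If $\eta_0$ and $\ep_0$ are small, it follows that $\|W\xi\|_2\geq\frac9{10}\|\xi\|_2$ for
$\xi=E\xi$. Since $D^2\leq D$, we get $\|DE\|\leq\frac12$, and so by (\ref{eqn:comm})
\begin{equation}\label{eqn:DN}
D^NE=(DE)^N+O(N^2\ep)=O(N^2\ep).
\end{equation}

Write $(1-t)^{-1/2}=\sum c_jt^j$, where $1=c_0\geq c_1\geq\dots>0$,
and let $p(t)=\sum_{j<2N}c_jt^j$.
For $0\leq t\leq1$ we have $0\leq1-\sqrt{1-t}\,p(t)\leq t^{2N}$.
Thus $Y=Wp(D)$ satisfies $0\leq1-Y^*Y\leq2D^{2N}$.
Moreover $(1-E')YE=O(N^3\ep)$ by (\ref{eqn:comm}).
For a unit vector $\xi=E\xi$ we conclude from (\ref{eqn:DN}) that
\[
\|E'Y\xi\|_2^2\geq1-2\|D^N\xi\|_2^2-\|(1-E')Y\xi\|_2^2\geq1-O(N^6\ep^2)=1-O(\ep^{17/10}).
\]
This proves the proposition.
\end{proof}

\section{Quantization on the universal cover}

\subsection{The linear case}
Let $(V,\om)$ be a symplectic vector space of dimension $2n$.
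The {\em twisted convolution} of two Schwartz functions is
\[
(f\#f')(v)=\int_Vf(w)f'(v-w)\,e^{\frac i2\om(v,w)}\,dw .
\]
For a compatible complex structure $J$ put $p_J(v)=(2\pi)^{-n}e^{-\om(v,Jv)/4}$.
Let $K_J$ be the line of $(n,0)$-forms, normed by $\om(\cdot,J\cdot)$,
and let $q_J$ send a complex $n$-form to its $(n,0)$-part.
The following lemma is classical. It is the reason for the half-form correction.

\begin{Lemma}\label{lem:linear}
We have $p_J\#p_J=p_J$, and $p_J\#f\#p_{J'}=0$ for every odd $f$.
There is a smooth nowhere vanishing function $c=c(J,J',J'')$ such that
\[
p_J\#p_{J'}\#p_{J''}=c\;p_J\#p_{J''},\qquad q_Jq_{J'}q_{J''}=c^{-2}\,q_Jq_{J''}.
\]
The map $q_{J'}:K_J\to K_{J'}$ has norm $c(J,J',J)^{-1}$.
\end{Lemma}

\begin{proof}
Twisted convolution is the composition law of the operators $\int f(v)e^{\nabla_v}dv$,
where $[\nabla_v,\nabla_w]=-i\om(v,w)$.
Take unitary coordinates $z$ for $J$ and use the faithful representation on Fock space in which
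$\nabla_{\partial/\partial\bar z}=2^{-1/2}\partial/\partial\zeta$ and
$\nabla_{\partial/\partial z}=-2^{-1/2}\zeta$; see \cite[Chapters 1 and 4]{Fo}.
The $(1,0)$-forms of $J'$ and $J''$ are spanned by the components of $dz+\alpha\,d\bar z$ and
$dz+\beta\,d\bar z$, for symmetric matrices $\alpha,\beta$ of norm less than one.
The function $p_{J'}$ acts as the orthogonal projection onto the common kernel of the
$\nabla_v$ with $v$ of type $(0,1)$ for $J'$.
This is the line spanned by $e_\alpha=\exp(-\frac12\zeta^T\alpha\zeta)$.
We have $\langle e_\beta,e_\alpha\rangle=\det(1-\bar\alpha\beta)^{-1/2}$.

It follows that $p_J\#f\#p_{J'}$ is always a multiple of the even function $p_J\#p_{J'}$,
so it vanishes for odd $f$. It also follows that the first identity holds with
\[
c^{-2}=\det(1-\bar\alpha\beta)/\det(1-\bar\alpha\alpha).
\]
Let $\theta_\alpha$ be the wedge product of the components of $dz+\alpha\,d\bar z$.
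The $(1,0)$-part of $dz+\beta\,d\bar z$ for $J'$ is
$(1-\beta\bar\alpha)(1-\alpha\bar\alpha)^{-1}(dz+\alpha\,d\bar z)$.
Hence $q_{J'}\theta_\beta=c^{-2}\theta_\alpha$, while $q_J\theta_\alpha=q_J\theta_\beta=\theta_0$.
This is the second identity.
The last assertion follows from $|\theta_\alpha|^2=\det(1-\bar\alpha\alpha)|\theta_0|^2$.
\end{proof}

\subsection{Admissible kernels}
Since $c_1(\tM)=0$, the canonical bundle of $\tM$ has a square root $\delta$.
We give it the metric and connection $\nabla^\delta$ induced by a Hermitian connection on the
canonical bundle of $M$.
Let $k$ be a large real number and put $h=k^{-1/2}$.
For nearby points let $\tau_k(x,y):\delta_y\to\delta_x$ be the parallel transport of
$\nabla^\delta-ik\lambda$ along the shortest geodesic.

\begin{Def}
A family of operators $X=(X_k)$ on $L^2(\tM,\delta)$ is {\em admissible} if $X_k$ has a kernel
$a_k(x,y)\tau_k(x,y)$, where the function $a_k$ vanishes for $d(x,y)>Ch^{1/2}$ and
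\[
h^{2n}a_k(x,\exp_xhv)=f_0(x,v)+hf_1(x,v)+O\big(h^2(1+|v|)^{-m}\big)
\]
for every $m$, uniformly for $x\in\tM$ and $h|v|$ less than the injectivity radius.
Here $f_0$ and $f_1$ are lifts of smooth functions on $TM$ which decay rapidly along the fibers
together with all their derivatives, $f_0$ is even in $v$, and $f_1$ is odd in $v$.
We call $f_0$ the {\em symbol} of $X$.
\end{Def}

By Schur's test $\|X_k\|=O(1)$.
The norm is $O(h)$ if $f_0=0$, and it is $O(1/k)$ if $f_0=f_1=0$.

For $\varphi=(\varphi,A)\in\widehat\cG$, the map $q_J\circ\varphi_*$ is an automorphism of the
canonical bundle covering $\varphi$. Since $\tM$ is simply connected, it has a square root
$m_\varphi(x):\delta_x\to\delta_{\varphi(x)}$, which we choose once and for all, with $m_1=1$.
Define a bounded invertible operator by
\[
\big(U_k(\varphi)\psi\big)(\varphi(x))=e^{ikA(x)}m_\varphi(x)\psi(x).
\]
By Lemma~\ref{lem:linear},
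\begin{equation}\label{eqn:U}
\begin{aligned}
U_k(\varphi)U_k(\varphi')&=\pm\,c\big(J,\varphi_*J,(\varphi\varphi')_*J\big)^{-1}\,U_k(\varphi\varphi'),\\
U_k(\varphi)^*U_k(\varphi)&=c(J,\varphi^*J,J)^{-1}.
\end{aligned}
\end{equation}
The sign is constant on $\tM$ and independent of $k$.

\begin{Lemma}\label{lem:calculus}
Let $X,X'$ be admissible with symbols $f_0,f_0'$.
\begin{enumerate}
\item $XX'$ is admissible with symbol $f_0\#f_0'$.
Its coefficient of $h$ is $f_1\#f_0'$ if $f_0=0$, and it is $f_0\#f_1'$ if $f_0'=0$.
\item For $b\in C^\infty(M)$, the families $bX$ and $Xb$ are admissible with symbol $bf_0$.
\item $U_k(\varphi)X_kU_k(\varphi)^{-1}$ is admissible with symbol $f_0\circ d\varphi^{-1}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Put $y=\exp_xhw$ and $z=\exp_xhv=\exp_yhu$, and identify $T_y\tM$ with $T_x\tM$ by parallel
transport. On the support of the integrand we have $|v|,|w|=O(h^{-1/2})$ and
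$|u-(v-w)|=O(h^{1/2}|v-w|)$.
The vector $hu$, the volume density and the symplectic area of the triangle $xyz$ are smooth
functions of $(x,hv,hw)$ which descend to $M$. So is the holonomy of $\nabla^\delta$ around the
triangle. Taylor's formula gives
\begin{gather*}
u=v-w+O(h^2),\qquad dy=h^{2n}(1+O(h^2))\,dw,\\
\tau_k(x,y)\tau_k(y,z)=e^{\frac i2\om(v,w)}\big(1+ih\,C_x(v,w)+O(h^2)\big)\tau_k(x,z),
\end{gather*}
where $C_x$ is a cubic form and the remainders grow polynomially in $(v,w)$.
We insert this in the integral over $y$ and expand $f_0'$ about $x$ with the horizontal derivative
$\nabla_w$. The leading term is $f_0\#f_0'$. The coefficient of $h$ is
\[
f_1\#f_0'+f_0\#f_1'
+\int f_0(w)\big(\nabla_wf_0'+iC_x(v,w)f_0'\big)(v-w)\,e^{\frac i2\om(v,w)}dw ,
\]
which is odd in $v$. The remainder is $h^2$ times an integral of a function which decays rapidly in
$w$ and $v-w$, so it decays rapidly in $v$.

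(2) This follows from $b(\exp_xhv)=b(x)+h\,db(v)+O(h^2|v|^2)$.

(3) Put $y=\exp_xhv$. Since $\varphi^*\lambda=\lambda+dA$ and $\varphi$ preserves volume, the new
kernel at $(\varphi(x),\varphi(y))$ is $a_k(x,y)e^{ik\theta+\theta'}\tau_k(\varphi(x),\varphi(y))$.
Here $\theta(x,y)$ is the symplectic area between the image of the geodesic $xy$ and the geodesic
joining its endpoints, and $\theta'(x,y)$ accounts for $m_\varphi$ and $\nabla^\delta$.
Both are smooth and $\Lambda$-invariant.
On the diagonal $\theta$ vanishes to third order and $\theta'$ vanishes.
Hence the exponential factor is $1+h\cdot(\text{an odd polynomial in }v)+O(h^2)$.
Finally, if $\varphi(y)=\exp_{\varphi(x)}hv'$, then
$v=d\varphi^{-1}v'+h\cdot(\text{a quadratic term in }v')+O(h^2)$.
Both corrections of order $h$ contribute odd terms, and the remainder is estimated as in (1).
\end{proof}

Let $P_k^0$ be the self-adjoint admissible family with
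\[
a_k(x,y)=p_k(x,y):=(k/2\pi)^ne^{-kd(x,y)^2/4}\quad\text{for }d(x,y)\leq h^{1/2},
\]
and $p_k=0$ elsewhere. Its symbol is $p_J$, so $(P^0_k)^2-P^0_k=O(h)$.
Let $\Pi_k$ be the spectral projection of $P_k^0$ for $(\frac12,\infty)$ and let $\cH_k$ be its
image. The admissible family $P_k=3(P_k^0)^2-2(P_k^0)^3$ also has symbol $p_J$, and
\begin{equation}\label{eqn:Pi}
\Pi_k=P_k^0+O(h),\qquad\Pi_k=P_k+O(1/k).
\end{equation}

\begin{Lemma}\label{lem:parity}
Let $P'$ be admissible with symbol $p_{J'}$ and $P'^2=P'+O(1/k)$.
If $X$ is admissible and its symbol satisfies $p_J\#f_0\#p_{J'}=p_J\#p_{J'}$, then
$PXP'=PP'+O(1/k)$.
\end{Lemma}

\begin{proof}
The family $X'=PXP'-PP'$ has symbol zero, and $X'=PX'P'+O(1/k)$.
By Lemma~\ref{lem:calculus}, the coefficient of $h$ in $PX'P'$ has the form
$p_J\#f\#p_{J'}$ with $f$ odd. It vanishes by Lemma~\ref{lem:linear}.
\end{proof}

\subsection{Almost representations from symplectomorphisms}
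For the rest of this section we fix a finitely presented Kazhdan group $G$ and a homomorphism
$G\to\widehat\cG$. Words $w\in F$ are also regarded as elements of $\widehat\cG$.
Put $Q_k(\varphi)=\Pi_kU_k(\varphi)\Pi_k$.

\begin{Prop}\label{prop:rep}
There are signs $z_w$, $w\in F$, and for large $k$ unitary representations $\rho_k$ of $F$ on
$\cH_k$, such that $\rho_k(w)=z_wQ_k(w)+O(1/k)$ for each $w$.
In particular $\rho_k$ is a $(C_0/k)$-representation for some constant $C_0$.
\end{Prop}

\begin{proof}
We omit $k$, and write $\approx$ for equality up to $O(1/k)$.
The family $P^\varphi=U(\varphi)PU(\varphi)^{-1}$ is admissible with symbol $p_{\varphi_*J}$,
and $(P^\varphi)^2\approx P^\varphi$.
By (\ref{eqn:U}), (\ref{eqn:Pi}), Lemma~\ref{lem:linear} and Lemma~\ref{lem:parity},
\begin{align*}
Q(\varphi)Q(\varphi')
&\approx\pm\,P\,P^\varphi\,c\big(J,\varphi_*J,(\varphi\varphi')_*J\big)^{-1}
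P^{\varphi\varphi'}U(\varphi\varphi')\\
&\approx\pm\,P\,P^{\varphi\varphi'}U(\varphi\varphi')\approx\pm\,Q(\varphi\varphi'),\\
Q(\varphi)^*Q(\varphi)
&\approx P\,c(J,\varphi^*J,J)^{-1}\big(U(\varphi)^{-1}PU(\varphi)\big)P\approx\Pi .
\end{align*}
Taking $\varphi'=\varphi^{-1}$ we see that $Q(\varphi)$ is invertible on $\cH_k$.
So it is within $O(1/k)$ of the unitary factor in its polar decomposition.
We define $\rho_k$ on the free generators to be this factor.
\end{proof}

\begin{Prop}\label{prop:start}
Let $\Om\subset\tM$ be a $G$-invariant Borel set of finite positive volume, and put
$\fix(w)=\vol\{x\in\Om:w(x)=x\}/\vol(\Om)$.
For large $k$ there are unit vectors $T_k=ET_k$ in $\HS(\cH_k,\cH_k)$ such that
\[
\limsup_{k\to\infty}\big|\Tr\big(T_k^*T_k\,\rho_k(w)\big)\big|\leq\fix(w)
\qquad\text{for every }w\in F.
\]
\end{Prop}

\begin{proof}
Let $1_\Om$ be the indicator function and $\nu_k=(k/2\pi)^n\vol(\Om)$.
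In this proof $\approx$ means equality up to $o(\nu_k^{1/2})$ in the Hilbert--Schmidt norm.
We have
\begin{equation}\label{eqn:gauss}
\int p_k(x,y)^2dy=(k/2\pi)^n(1+o(1))
\end{equation}
uniformly in $x$. Hence $\|1_\Om P^0\|_2^2=\nu_k(1+o(1))$.
Approximating $1_\Om$ in $L^2$ by continuous functions with compact support,
we also get $1_\Om P^0\approx P^01_\Om$.
Since $(P^0)^2-P^0$ has symbol zero, $1_\Om((P^0)^2-P^0)\approx0$.
By functional calculus, $\Pi-P^0$ is the product of $(P^0)^2-P^0$ and an operator of norm at most
two. Therefore the self-adjoint operator $T=\Pi1_\Om\Pi$ satisfies
\[
T\approx1_\Om\Pi\approx\Pi1_\Om\approx1_\Om P^0 .
\]
As $U(s)$ commutes with $1_\Om$, it follows that $Q(s)T\approx TQ(s)$.
So $s\cdot T\approx T$, and $ET\approx T$ by (\ref{eqn:E}). Put $T_k=ET/\|ET\|_2$.
Up to $o(1)$, the quantity to be estimated is
\[
\nu_k^{-1}\big|\langle U(w)1_\Om P^0,1_\Om P^0\rangle\big|
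\leq\nu_k^{-1}\int_\Om|m_w(x)|\int p_k(x,y)\,p_k(w(x),y)\,dy\,dx .
\]
The inner integral is bounded as in (\ref{eqn:gauss}), and it vanishes for large $k$ if $w(x)\neq x$.
At a density point of the fixed point set of $w$ we have $dw=1$ and so $|m_w|=1$.
The claim follows by dominated convergence.
\end{proof}

\subsection{Changing the level}
We now use the vanishing of the flux. We write $\ell^2=\ell^2(\Lambda)$.

\begin{Prop}\label{prop:level}
Assume that $\Lambda$ has property A. For every $\eta>0$ there is $t_0>0$ such that the following
hold for all sufficiently large $k$.
\begin{enumerate}
\item If $|t|\leq t_0$, there is an $\eta$-intertwiner $\cH_k\to\cH_{k+t}\otimes\ell^2$ from
$\rho_k$ to $\rho_{k+t}\otimes1$.
\item There are an integer $d$ and contractions $\vartheta(s)$ on $\C^d$, depending on $k$, with an
$\eta$-intertwiner $\cH_k\to\C^d\otimes\ell^2$ from $\rho_k$ to $\vartheta\otimes1$.
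\end{enumerate}
\end{Prop}

\begin{proof}
(1) Let $\ell\geq1$ bound the displacement of all $s\in S$.
Let $\eta_1$ be much smaller than $\eta$, and take $R$ and $\chi_\gamma$ for $\ell,\eta_1$ as in
Definition~\ref{def:A}. Define an isometry $L^2(\tM,\delta)\to L^2(\tM,\delta)\otimes\ell^2$ by
\[
V_0\psi=\big(\chi_\gamma e^{-itB_\gamma}\psi\big)_{\gamma\in\Lambda}.
\]
Let $(\varphi,A)$ be the image of $s\in S$.
We compare the $\gamma$-components of $(U_{k+t}(s)\otimes1)V_0\psi$ and $V_0U_k(s)\psi$ at
$\varphi(x)$. By (\ref{eqn:flux}) they are obtained by multiplying one and the same vector,
of length $|m_\varphi(x)\psi(x)|$, by
\[
\chi_\gamma(x)\,e^{itA(\gamma x)}\qquad\text{and}\qquad\chi_\gamma(\varphi(x)).
\]
If $\chi_\gamma(x)\neq0$ then $\gamma x\in B(R)$. Hence
\[
\|(U_{k+t}(s)\otimes1)V_0-V_0U_k(s)\|\leq\max|m_\varphi|\cdot\big(\eta_1+|t|\sup_{B(R)}|A|\big).
\]
In the same way, the $\gamma$-components of the kernels of $(P^0_{k+t}\otimes1)V_0$ and $V_0P_k^0$
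are, up to a common unitary factor,
\[
p_{k+t}(x,y)\chi_\gamma(y)\exp\Big(it\int_y^x\gamma^*\lambda\Big)
\qquad\text{and}\qquad p_k(x,y)\chi_\gamma(x).
\]
The form $\gamma^*\lambda$ is bounded on $\gamma^{-1}B(R+1)$ independently of $\gamma$.
So for $|t|\leq1$ the exponential is $1+O(h^{1/2})$ wherever the first expression is non-zero.
Also $\int|p_{k+t}-p_k|\,dy\to0$ and $\int p_k\,dy\to1$ uniformly. Schur's test gives
\[
\|(P^0_{k+t}\otimes1)V_0-V_0P_k^0\|\leq\eta_1+o(1).
\]
Choose $t_0\leq1$ with $t_0\sup_{B(R)}|A|\leq\eta_1$ for all $s\in S$.
By (\ref{eqn:Pi}) and Proposition~\ref{prop:rep}, the restriction $V$ of $(\Pi_{k+t}\otimes1)V_0$ to
$\cH_k$ is a $C\eta_1$-intertwiner for large $k$, where $C$ depends only on the action.

(2) Take $t=0$ above and fix $k$. Let $1_\gamma$ be the indicator function of $\gamma^{-1}B(R)$,
and let $\Pi^\gamma$ be the spectral projection of $\Pi1_\gamma\Pi$ for $(\eta_1^2,1]$.
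Then $\|(\Pi-\Pi^\gamma)1_\gamma\|\leq\eta_1$ and
\[
\operatorname{rank}\Pi^\gamma\leq\eta_1^{-2}\|1_\gamma\Pi\|_2^2
\leq4\eta_1^{-2}\|1_\gamma P^0\|_2^2\leq d_0
\]
for an integer $d_0$ independent of $\gamma$.
The contraction $\psi\mapsto(\Pi^\gamma\chi_\gamma\psi)_\gamma$ is within $\eta_1$ of $V$.
Hence it is a $(C+1)\eta_1$-intertwiner from $\rho_k$ to
$\bigoplus_\gamma\Pi^\gamma\rho_k(s)\Pi^\gamma$.
Extending by zero, we regard each $(\Pi^\gamma\rho_k(s)\Pi^\gamma)_{s\in S}$ as a tuple of
contractions on $\C^{d_0}$. The space of such tuples has a finite $\eta_1$-net.
Let $\vartheta$ be the direct sum of the members of the net,
and place the $\gamma$-component in the summand of a nearest member.
This gives a $(C+2)\eta_1$-intertwiner from $\rho_k$ to $\vartheta\otimes1$.
\end{proof}

\section{Proof of Main Theorem}

We first prove a statement which needs only property A.

\begin{Thm}\label{thm:set}
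Let $(M,\om)$ be a closed connected symplectically aspherical manifold whose fundamental group has
property A. If a Kazhdan subgroup of $\cG$ preserves a Borel set $\Om\subset\tM$ of finite positive
volume, then it is finite.
\end{Thm}

\begin{proof}
By Lemma~\ref{lem:central} and Shalom's theorem, after passing to a subgroup of finite index,
the group is the image of a finitely presented Kazhdan group $G$ under a homomorphism
$G\to\widehat\cG\to\cG$.

Suppose first that the points of $\Om$ with finite orbit have positive volume.
There are countably many subgroups of finite index in $G$,
so one of them fixes a set of positive volume pointwise.
It acts trivially on the tangent space at a density point of this set,
and so it acts trivially on $\tM$ by Theorem~\ref{thm:thurston}. In this case we are done.

Suppose now that almost every orbit in $\Om$ is infinite. We will derive a contradiction.
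On an infinite orbit the return probabilities of the lazy random walk tend to zero,
because there is no non-zero invariant $\ell^2$-function.
If $w,w'$ are independent positions of the walk after $N$ steps, integration over $\Om$ gives
\begin{equation}\label{eqn:return}
\EE\big[\fix(w^{-1}w')\big]\to0\qquad\text{as }N\to\infty .
\end{equation}

Let $t_0$ be given by Proposition~\ref{prop:level} for the constant $\eta_0$ of
Proposition~\ref{prop:step}.
Let $\eta\leq\frac14$ be a small constant, depending only on the presentation, to be specified in
Step 3. Then fix a large $k_0$ and put $k_j=k_0+jt_0$.
Finally let $L$ be an integer which will tend to infinity, and write
$\cH=\cH_{k_L}$ and $\varrho=\rho_{k_L}$.

\medskip\noindent{\em Step 1: Descent to the level $k_0$.}
We construct vectors
\[
\xi_j\in\HS\big(\cH,\ \cH_{k_j}\otimes(\ell^2)^{\otimes(L-j)}\big),\qquad j=L,\dots,0,
\]
of norm at most one, where $F$ acts through $\varrho$ and $\rho_{k_j}\otimes1$.
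Let $\xi_L=T_{k_L}$ be the vector of Proposition~\ref{prop:start}.
By Proposition~\ref{prop:level}(1) there is an $\eta_0$-intertwiner from $\rho_{k_j}\otimes1$ to
$\rho_{k_{j-1}}\otimes1$.
Let $Y_j$ be the contraction given by Proposition~\ref{prop:step} with $\ep=C_0/k_{j-1}$, and put
\[
\xi_{j-1}=\mu^{N_j}(Y_j\xi_j),\qquad N_j=\lceil k_j^{1/4}\rceil .
\]
Then $\|\xi_{j-1}-E\xi_{j-1}\|_2\leq(1-\kappa)^{N_j}\leq k_j^{-2}$.
By Lemma~\ref{lem:gap} and Proposition~\ref{prop:step},
\begin{align*}
\|E\xi_{j-1}\|_2&\geq\|E(Y_j\xi_j)\|_2-CN_j\ep^2\\
&\geq\|E\xi_j\|_2-\ep^{3/2}-\|\xi_j-E\xi_j\|_2-CN_j\ep^2
\ \geq\ \|E\xi_j\|_2-C'k_j^{-3/2}.
\end{align*}
Now $\sum_{j\geq1}k_j^{-3/2}\leq2t_0^{-1}k_0^{-1/2}$.
Together with (\ref{eqn:E}), this shows that for a sufficiently large $k_0$ and {\em every} $L$,
\begin{equation}\label{eqn:xi0}
\|\xi_0\|_2\geq\tfrac34,\qquad\|s\cdot\xi_0-\xi_0\|_2\leq\eta\quad\text{for }s\in S.
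\end{equation}

\medskip\noindent{\em Step 2: An upper bound for $\xi_0^*\xi_0$.}
For a trace class operator $X$ on $\cH$ put
$\Phi(X)=\frac12X+\frac1{2|S|}\sum_s\varrho(s)X\varrho(s)^{-1}$.
The map $\xi\mapsto\xi^*\xi$ is operator convex, so $(\mu\xi)^*(\mu\xi)\leq\Phi(\xi^*\xi)$.
Also $(Y_j\xi)^*(Y_j\xi)\leq\xi^*\xi$. Therefore
\begin{equation}\label{eqn:dom}
\xi_0^*\xi_0\leq\sigma:=\Phi^{N_*}(\xi_L^*\xi_L),\qquad
N_*=\sum_{j=1}^LN_j=O(k_L^{5/4}),
\end{equation}
and $\Tr\sigma=1$.
We have $\sigma=\EE[(w\cdot\xi_L)^*(w\cdot\xi_L)]$ for the walk with $N_*$ steps.
Since $\xi_L=E\xi_L$, Lemma~\ref{lem:gap} gives
\[
\|\sigma-\xi_L^*\xi_L\|_1^2\leq4\,\EE\|w\cdot\xi_L-\xi_L\|_2^2
=8\langle(1-\mu^{N_*})\xi_L,\xi_L\rangle=O(N_*k_L^{-2}),
\]
which tends to zero. By Proposition~\ref{prop:start}, for each fixed $w\in F$,
\begin{equation}\label{eqn:char}
\limsup_{L\to\infty}|\Tr(\sigma\varrho(w))|\leq\fix(w).
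\end{equation}

\medskip\noindent{\em Step 3: An almost invariant operator of bounded rank.}
Let $d$, $\vartheta$ and $V$ be given by Proposition~\ref{prop:level}(2) for $\eta$ and $k=k_0$.
They do not depend on $L$.
The operator $(V\otimes1)\xi_0$ has $d$ components $\zeta_1,\dots,\zeta_d$ in
$\cK=\HS(\cH,(\ell^2)^{\otimes(L+1)})$.
The formula $\varpi(w)\zeta=\zeta\varrho(w)^{-1}$ defines a $(C_0/k_L)$-representation on $\cK$.
Let $Z:\C^d\to\cK$ send the standard basis to $\zeta_1,\dots,\zeta_d$, and put
$Z_s=\varpi(s)Z\vartheta(s)^T$. By (\ref{eqn:xi0}),
\[
\tfrac12\leq\|Z\|_2\leq1,\qquad\|Z_s-Z\|_2\leq2\eta .
\]
Hence $\|Z_sZ_s^*-ZZ^*\|_1\leq4\eta$.
The operator $\varpi(s)ZZ^*\varpi(s)^{-1}-Z_sZ_s^*$ is positive and has trace at most $4\eta$.
We apply the Powers--St{\o}rmer inequality $\|X^{1/2}-X'^{1/2}\|_2^2\leq\|X-X'\|_1$ for positive
operators \cite{BO}. It shows that $\Xi=(ZZ^*)^{1/2}\in\HS(\cK,\cK)$ satisfies
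\[
\operatorname{rank}\Xi\leq d,\qquad\|\Xi\|_2\geq\tfrac12,\qquad\|s\cdot\Xi-\Xi\|_2^2\leq8\eta .
\]
We choose $\eta$ so small that (\ref{eqn:E}) gives $\|E\Xi\|_2\geq\frac14$.
Then by Lemma~\ref{lem:gap}, for every fixed $N$,
\begin{equation}\label{eqn:lower}
\liminf_{L\to\infty}\langle\mu^N\Xi,\Xi\rangle\geq\tfrac1{16}.
\end{equation}

\medskip\noindent{\em Step 4: The contradiction.}
The bound on the rank gives
\[
\langle w\cdot\Xi,\Xi\rangle^2\leq\|\Xi\varpi(w)\Xi\|_1^2\leq d\,\|\Xi\varpi(w)\Xi\|_2^2
=d\sum_{a,b=1}^d|\langle\varpi(w)\zeta_a,\zeta_b\rangle|^2 .
\]
By (\ref{eqn:dom}) we have $\zeta_a^*\zeta_a\leq\sigma$, so $\zeta_a=X_a\sigma^{1/2}$ for a
contraction $X_a$. Consider the unit vectors $v_w=\sigma^{1/2}\varrho(w)^{-1}$ in $\HS(\cH,\cH)$.
Then
\[
\langle\varpi(w)\zeta_a,\zeta_b\rangle=\langle v_w,X_a^*\zeta_b\rangle,\qquad
\langle v_w,v_{w'}\rangle=\Tr\big(\sigma\varrho(w^{-1}w')\big).
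\]
Let $w,w'$ be independent positions of the walk after $N$ steps.
The norm of the operator $\EE[\langle\,\cdot\,,v_w\rangle v_w]$ is at most its Hilbert--Schmidt
norm. Hence $\EE|\langle v_w,u\rangle|^2\leq(\EE|\langle v_w,v_{w'}\rangle|^2)^{1/2}$ whenever
$\|u\|_2\leq1$. We obtain
\[
\langle\mu^N\Xi,\Xi\rangle^2\leq\EE\big[\langle w\cdot\Xi,\Xi\rangle^2\big]
\leq d^3\Big(\EE\,\big|\Tr(\sigma\varrho(w^{-1}w'))\big|^2\Big)^{1/2}.
\]
Let $L\to\infty$. By (\ref{eqn:char}) and (\ref{eqn:lower}),
\[
2^{-8}\leq d^3\big(\EE[\fix(w^{-1}w')]\big)^{1/2}
\]
for every $N$. This contradicts (\ref{eqn:return}) and proves the theorem.
\end{proof}

We now prove Main Theorem.
After passing to a subgroup of finite index, $G$ has trivial image in $\mathit{Out}(\Lambda)$.
By Lemma~\ref{lem:central} there is a Kazhdan group $G'\subset\cG$ which projects onto a finite index
subgroup of the image of $G$ in $\Symp(M,\om)$.
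In both cases $\Lambda$ has property A.
So by Theorem~\ref{thm:set} it suffices to find a $G'$-invariant subset of $\tM$ of finite positive
volume. In case (i) this is Lemma~\ref{lem:set}.

In case (ii), $\Lambda$ is not virtually cyclic, since $[\om]$ defines a non-zero class in
$H^2(\Lambda,\R)$. Hence its center $Z$ is finite.
The lattice $G$ acts on $\tM/Z$ and commutes with $\Lambda/Z$.
A Borel fundamental domain turns this action into a cocycle $G\times M\to\Lambda/Z$.
By a theorem of Adams \cite{Ad}, every cocycle from an ergodic probability preserving action of a
connected simple Lie group with finite center and real rank at least two
into a word hyperbolic group is cohomologous to a cocycle with values in a finite subgroup.
By inducing the action, the same holds for lattices.
Thus, over almost every ergodic component of $M$, the covering carries a non-zero $G$-invariant
$L^2$-function. Taking the direct integral, we find a non-zero invariant function
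$\psi\in L^2(\tM/Z)$.
For small $t>0$, the preimage of $\{|\psi|>t\}$ in $\tM$ is the required set.
This proves Main Theorem.

\end{document}
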